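\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,linktocpage,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Bir}{\mathrm{Bir}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Equivariant K\"ahler and projective models}
\author{Claude}
\date{Autonomous unpublished manuscript}

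\begin{document}

\begin{abstract}
We prove that every compact complex space in Fujiki's class $\cC$ has a K\"ahler modification to which all its automorphisms lift. This was known for groups of automorphisms that fix a big class, a condition which excludes positive entropy. The same method makes Chow's lemma equivariant under the full automorphism group, for varieties and algebraic spaces in any characteristic.

One step of the proof is a K\"ahler analogue of the Chevalley--Kleiman projectivity criterion.

As applications, we construct an equivariant projective algebraic reduction for every compact complex manifold, and we transfer to the class $\cC$ structure theorems on automorphism groups of K\"ahler manifolds.

\noindent{\it 2020 Mathematics Subject Classification. --- 32J27, 32M05, 14J50, 14E05}
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A compact complex space $X$, always assumed to be reduced and irreducible, belongs to \emph{Fujiki's class} $\cC$ if there is a modification
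$$\pi\colon Y\to X$$
where $Y$ is a compact K\"ahler manifold (\emph{see} \cite{Fu,Va}). We call $\pi$ a \emph{K\"ahler model} of $X$. The class contains all complete complex algebraic varieties and all Moishezon spaces. In algebraic geometry, the counterpart is Chow's lemma: every variety $X$ has a \emph{quasi-projective model}, that is, a projective birational morphism $\pi\colon Y\to X$ with $Y$ quasi-projective.

If $G$ is a subgroup of $\Aut(X)$, we say that a model is \emph{$G$-equivariant} when $\pi^{-1}g\pi$ is an automorphism of $Y$ for each $g\in G$. Such a model is known to exist when
\begin{enumerate}
\item $G$ is finite, since finitely many models are dominated by a common one;
\item $G$ is a linear algebraic group acting on a variety, by Sumihiro \cite{Su} and Reichstein--Youssin \cite[Proposition 5]{RY} (\emph{see} \cite{Br} for related results on non-affine groups);
\item $X$ is a manifold in the class $\cC$ and $G$ fixes a big $(1,1)$-class, by Jia--Meng \cite{JM}.
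\end{enumerate}
These results leave open the case $G=\Aut(X)$, and even the case of one automorphism: the stabiliser of a big class has finitely many connected components \cite{JM}, so it contains no element of positive entropy. In the absence of an equivariant model, statements such as the Jordan property have had to be extended to the class $\cC$ by separate arguments \cite{PS,MPZ}.

We will show that an equivariant model always exists (Theorems~\ref{ThmB} and~\ref{ThmC}). The difficulty is that a model is obtained by blowing up an ideal whose $G$-orbit may be infinite. It turns out that only the periodic subsets of its zero locus have to be removed.

\medskip

Let $X$ be a compact complex manifold. We call a Zariski open set $U\subset X$ \emph{admissible} if some K\"ahler current on $X$ has zero Lelong number at each point of $U$. In Section~\ref{Sec:adm} we prove the following (Proposition~\ref{Pro:finite} and Corollary~\ref{Cor:CK}):

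\begin{theoalph}\label{ThmA}
Let $X$ be a compact manifold in the class $\cC$, and let $h=h^{1,1}(X)$.
\begin{enumerate}
\item There are only finitely many maximal admissible open sets in $X$.
\item The manifold $X$ is K\"ahler if and only if, for any $h+1$ points of $X$, some K\"ahler model is an isomorphism over a neighbourhood of these points.
\end{enumerate}
\end{theoalph}

This is a transcendental version of theorems of Kleiman \cite{Kl}, W{\l}odarczyk \cite{W1} and Benoist \cite{Be} on quasi-projective open sets, and the proof follows their strategy. It implies that the complement of a maximal admissible open set is periodic under $\Aut(X)$. Section~\ref{Sec:periodic} explains how to shrink the periodic part of the zero locus of an ideal by equivariant blow-ups. Alternating the two steps gives our main result (Proposition~\ref{Pro:Kahler} and Corollary~\ref{Cor:singular}):

\begin{theoalph}\label{ThmB}
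Every compact complex space $X$ in the class $\cC$ has an $\Aut(X)$-equivariant K\"ahler model. If $X$ is smooth, one obtains such a model by finitely many blow-ups along smooth $\Aut(X)$-invariant centres.
\end{theoalph}

The algebraic version needs neither completeness nor resolution of singularities (Proposition~\ref{Pro:Chow} and Corollary~\ref{Cor:Chow}):

\begin{theoalph}\label{ThmC}
Let $X$ be a variety, or more generally an integral separated algebraic space of finite type, over an algebraically closed field of any characteristic. Then $X$ has an $\Aut(X)$-equivariant normal quasi-projective model. This model is projective if $X$ is complete.
\end{theoalph}

We give applications in \S\,\ref{Sec:applications}. The first concerns arbitrary compact complex manifolds, the second concerns endomorphisms, and the third records some properties that automorphism groups inherit from the K\"ahler case.

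\begin{theoalph}\label{ThmD}
Let $X$ be a compact complex manifold. There are an $\Aut(X)$-equivariant modification $X'\to X$, a projective manifold $V$ on which $\Aut(X)$ acts by automorphisms, and an equivariant holomorphic map $X'\to V$ which identifies $\C(V)$ with the field of meromorphic functions of $X$.
\end{theoalph}

\begin{theoalph}\label{ThmE}
Let $X$ be a non-K\"ahler compact manifold of dimension $n$ in the class~$\cC$. There is a non-empty analytic subset $N\subset X$, all of whose components have dimension between $1$ and $n-2$, such that $f^{-1}(N)=N$ for every finite holomorphic map $f\colon X\to X$.
\end{theoalph}

\begin{theoalph}\label{ThmF}
Let $X$ be a compact complex space of dimension $n\geq 1$ in the class $\cC$, and let $G$ be a subgroup of $\Aut(X)$.
\begin{enumerate}
\item Either $G$ is virtually solvable, or it contains a non-abelian free group.
\item If $G$ is abelian and all its non-trivial elements have positive topological entropy, then $G$ is free abelian of rank at most $n-1$.
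\item If $G$ is isomorphic to a lattice in a connected simple Lie group with finite centre and real rank $r\geq 2$, then $r\leq n$.
\end{enumerate}
\end{theoalph}

\begin{rem}
In Theorem~\ref{ThmC}, the model need not have an equivariant completion. For instance, the automorphism $(x,y)\mapsto(x,xy)$ of $(\C^*)^2$ has linear degree growth, so it is not conjugate to an automorphism of a projective surface \cite[Theorem 0.2]{DF}.
\end{rem}

\section{Admissible open sets}\label{Sec:adm}

\subsection{K\"ahler currents}

Manifolds are connected unless otherwise stated. In this section $X$ is a compact complex manifold and $\omega$ is a Hermitian form on $X$. The Zariski topology of $X$, whose closed sets are the analytic subsets, is Noetherian. By an \emph{ideal} we mean a non-zero coherent sheaf of ideals $I$, and we denote its zero locus by $V(I)$. We normalise $dd^c$ so that $dd^c\log|s|$ is the current of integration on the divisor of $s$.

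Closed real $(1,1)$-forms, or currents, modulo the image of $dd^c$ form the finite-dimensional Bott--Chern space $H^{1,1}_{\mathrm{BC}}(X,\mathbb{R})$. Its dimension is $h^{1,1}(X)$ when $X$ is in the class $\cC$.

A \emph{K\"ahler current} is a closed real $(1,1)$-current $T$ such that $T\geq\varepsilon\omega$ for some $\varepsilon>0$. We write $\nu(T,x)$ for its Lelong number at $x$. If $\pi\colon Y\to X$ is a K\"ahler model, the direct image of a K\"ahler form is a K\"ahler current, which is smooth on the Zariski open set over which $\pi$ is an isomorphism. This open set is therefore admissible.

We use Demailly's regularisation theorem in the following form.

\begin{thm}[{\cite{De}; \emph{see} also \cite[Theorem 3.2]{DP}, \cite[\S 2]{Bo}}]\label{Thm:Dem}
Let $T$ be a K\"ahler current on $X$. There are a K\"ahler current $T'$ in the same class, an ideal $I$ and a number $c>0$ such that
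\begin{enumerate}
\item $T'$ is smooth outside $V(I)$, and its local potentials are of the form $c\log\sum_i|f_i|+O(1)$, where the $f_i$ are local generators of $I$;
\item $\nu(T',x)\leq\nu(T,x)$ for all $x\in X$.
\end{enumerate}
\end{thm}

When (1) holds, we say that $T'$ has \emph{analytic singularities along $I$}. Its Lelong numbers are then positive exactly on $V(I)$. Hence the set where the Lelong numbers of $T$ vanish is contained in the admissible open set $X\setminus V(I)$. Moreover, $X$ itself is admissible if and only if it is K\"ahler.

The next two lemmas are standard, and we recall their proofs.

\begin{lem}\label{Lem:max}
Let $X'$ be a compact complex manifold, possibly disconnected, of pure dimension $\dim X$, and let $f\colon X'\to X$ be a finite surjective holomorphic map. Let $\theta$ be a smooth closed real $(1,1)$-form on $X$ and $\varphi$ a quasi-plurisubharmonic function on $X'$ such that $f^*\theta+dd^c\varphi$ is a K\"ahler current. Put
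$$\psi(x)=\max_{f(y)=x}\varphi(y).$$
Then $\theta+dd^c\psi$ is a K\"ahler current.

In particular, if $T_1,\dots,T_m$ are K\"ahler currents on $X$ in the same class, there is a K\"ahler current $T$ with $\nu(T,x)\leq\min_i\nu(T_i,x)$ for all $x$.
\end{lem}

\begin{proof}
Choose $\varepsilon>0$ with $f^*\theta+dd^c\varphi\geq\varepsilon f^*\omega$. On a small ball $B\subset X$, take smooth functions $u$, $\rho$ such that $\theta=dd^cu$ and $\frac12\omega\leq dd^c\rho\leq\omega$. The function $\varphi+(u-\varepsilon\rho)\circ f$ is plurisubharmonic on $f^{-1}(B)$. Its maximum along the fibres, which is $\psi+u-\varepsilon\rho$, is thus plurisubharmonic on $B$. This gives $\theta+dd^c\psi\geq\frac{\varepsilon}{2}\omega$.

For the last assertion, write $T_i=\theta+dd^c\varphi_i$ and take for $X'$ a disjoint union of $m$ copies of $X$. The inequality on Lelong numbers follows from $\psi\geq\varphi_i$.
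\end{proof}

\begin{lem}\label{Lem:pull}
Let $T$ be a K\"ahler current on $X$ with analytic singularities along $I$, and let $\beta\colon X'\to X$ be a composition of blow-ups along smooth centres. Suppose that $I\cO_{X'}=\cL\cdot I'$, where $\cL$ and $I'$ are ideals and $\cL$ is invertible. Then $X'\setminus V(I')$ is admissible.
\end{lem}

\begin{proof}
We may assume that $T\geq\omega$. Write $\cL=\cO(-E)$, and let $s$ be a local equation of $E$. If $u=c\log\sum|f_i|+O(1)$ is a local potential of $T$, the functions $f_i'=(f_i\circ\beta)/s$ generate $I'$, and
$$u\circ\beta-c\log|s|=c\log\sum|f_i'|+O(1)$$
outside $E$. This function is plurisubharmonic there and is locally bounded above near $E$, so it extends to a plurisubharmonic function. Hence $R=\beta^*T-c[E]$ is a closed positive current whose potentials are locally bounded outside $V(I')$. The inequality $R\geq\beta^*\omega$ holds outside $E$. It holds everywhere, because $R$ is positive and $E$ has measure zero.

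There is a smooth closed real $(1,1)$-form $\eta$ on $X'$ with $\beta^*\omega+\eta>0$. For a single blow-up with exceptional divisor $D$, take a small multiple of the curvature of a metric on $\cO(-D)$ which is positive along the fibres; the general case follows by induction. Then $R+\eta$ is a K\"ahler current with zero Lelong numbers outside $V(I')$.
\end{proof}

\subsection{Maximal admissible open sets}

We now assume that $X$ is in the class $\cC$, and put $r=h^{1,1}(X)+1$. By Noetherianity, each admissible open set is contained in a maximal one.

\begin{lem}\label{Lem:Helly}
A Zariski open set $U\subset X$ is admissible as soon as any $r$ points of $U$ lie in a common admissible open set.
\end{lem}

\begin{proof}
The empty set is admissible, so let $U$ be non-empty. The Zariski topology of $X^r$ being Noetherian, there are admissible open sets $U_1,\dots,U_m$ with
$$U^r\subset U_1^r\cup\dots\cup U_m^r.$$
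Let $T_i$ be a K\"ahler current with zero Lelong numbers on $U_i$, and let $\alpha_i$ be its class. For $x\in U$, put $S(x)=\{i\mid x\in U_i\}$ and let $C_x$ be the convex hull of $\{\alpha_i\mid i\in S(x)\}$.

The $C_x$ form a finite family of convex subsets of a real vector space of dimension $r-1$. Any $r$ of them have a common point: if $(x_1,\dots,x_r)\in U_i^r$, then $\alpha_i$ belongs to each $C_{x_j}$. By Helly's theorem, some class $\alpha$ belongs to all the $C_x$.

For each of the finitely many sets $S$ of the form $S(x)$, there is thus a convex combination $T_S$ of the currents $T_i$, $i\in S$, whose class is $\alpha$. It is a K\"ahler current, and $\nu(T_S,x)=0$ whenever $S(x)=S$. Applying Lemma~\ref{Lem:max} to the $T_S$, we get a K\"ahler current with zero Lelong numbers on $U$.
\end{proof}

\begin{pro}\label{Pro:finite}
The manifold $X$ has only finitely many maximal admissible open sets.
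\end{pro}

\begin{proof}
The union of the sets $U^r$, for $U$ admissible, is Zariski open in $X^r$. Let $B_1,\dots,B_s$ be the irreducible components of its complement, and let $p_1,\dots,p_r\colon X^r\to X$ be the projections. By Lemma~\ref{Lem:Helly}, a Zariski open set $U$ is admissible if and only if
$$B_j\subset p_1^{-1}(X\setminus U)\cup\dots\cup p_r^{-1}(X\setminus U)\qquad\text{for all } j.$$
As $B_j$ is irreducible, this means that $U$ is contained in
$$U_\sigma=X\setminus\bigcup_{j=1}^s p_{\sigma(j)}(B_j)$$
for some map $\sigma\colon\{1,\dots,s\}\to\{1,\dots,r\}$. Each $U_\sigma$ is Zariski open by Remmert's proper mapping theorem, and is admissible by the same criterion. Every maximal admissible open set is therefore one of the $U_\sigma$.
\end{proof}

\begin{cor}\label{Cor:CK}
The manifold $X$ is K\"ahler if and only if, for any $r$ points of $X$, some K\"ahler model is an isomorphism over a neighbourhood of these points.
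\end{cor}

\begin{proof}
If the condition holds, Lemma~\ref{Lem:Helly} applies to $U=X$. Conversely, if $X$ is K\"ahler, the identity is a K\"ahler model.
\end{proof}

\section{On the periodic zeros of an ideal}\label{Sec:periodic}

In this section $G$ is any group acting by automorphisms on $X$, in one of two settings:
\begin{itemize}
\item[(an)] $X$ is a compact complex manifold;
\item[(alg)] $X$ is a normal integral separated algebraic space of finite type over an algebraically closed field.
\end{itemize}
Closed sets are Zariski closed, and $\dim\emptyset=-1$. A closed set is \emph{periodic} if its stabiliser has finite index in $G$. In both settings increasing chains of ideals are stationary. So for any ideal $I$ and any subgroup $H\subset G$, the sum
$$I_H=\sum_{h\in H}h^*I$$
is an $H$-invariant ideal.

A \emph{$G$-tower} $\pi\colon Y\to X$ is a finite composition of blow-ups along smooth, possibly disconnected, $G$-invariant centres in case (an), and of normalised blow-ups of $G$-invariant ideals in case (alg). The action of $G$ lifts at each step, and $Y$ is of the same type as $X$. We need two facts.
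\begin{itemize}
\item[(T1)] We have $\pi_*\cO_Y=\cO_X$, and there is a $G$-invariant invertible ideal $\cA\subset\cO_Y$ which is $\pi$-ample. One takes for $\cA$ a product of suitable powers of the pull-backs of the ideals blown up.
\item[(T2)] If $J$ is a $G$-invariant ideal on $Y$, there is a $G$-tower $\beta\colon Y'\to Y$ which is an isomorphism over $Y\setminus V(J)$ and such that $J\cO_{Y'}$ is invertible. In case (alg) this is the normalised blow-up of $J$. In case (an) it is the canonical principalisation of $J$, which commutes with isomorphisms \cite{BM,W2}.
\end{itemize}

\begin{pro}\label{Pro:periodic}
Let $\pi\colon Y\to X$ be a $G$-tower and $I$ an ideal on $Y$, and suppose that $k=\dim\pi(V(I))$ is non-negative. There are a $G$-tower $\beta\colon Y'\to Y$ and a factorisation $I\cO_{Y'}=\cL\cdot I'$ into ideals, with $\cL$ invertible, such that
\begin{enumerate}
\item $\beta$ is an isomorphism over the complement of finitely many $G$-translates of $V(I)$;
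\item every periodic closed set $F\subset V(I')$ satisfies $\dim\pi\beta(F)<k$.
\end{enumerate}
\end{pro}

\begin{proof}
We first choose a subgroup of finite index. Let $\cA$ be as in (T1). After replacing it with a power, we may assume that $I\cA$ is generated by its sections over $X$. Consider the ideals
$$\fa=\pi_*(I\cA)\ \subset\ \fb=\pi_*\cA$$
on $X$. Then $\fa\cO_Y=I\cA$, the ideal $\fb$ is $G$-invariant, and $\fb/\fa$ is supported in $\pi(V(I))$. For every subgroup $H\subset G$, we thus have
\begin{equation}\label{eq:aH}
\fa\subset\fa_H\subset\fb\qquad\text{and}\qquad\fa_H\cO_Y=I_H\cA.
\end{equation}

If $\mathcal{Q}$ is a coherent sheaf on $X$ whose support has dimension at most $k$, denote by $\ell(\mathcal{Q})$ the sum of its generic lengths along the $k$-dimensional components of the support. This non-negative integer is additive in exact sequences, and vanishes exactly when the support has dimension less than $k$. Among the subgroups of finite index of $G$, choose one, say $H$, for which $\ell(\fa_H/\fa)$ is minimal.

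Let $H'\subset H$ be any subgroup of finite index. Since $\fa_{H'}\subset\fa_H$, minimality gives $\ell(\fa_H/\fa_{H'})=0$. So the support $Z_{H'}$ of $\fa_H/\fa_{H'}$ has dimension less than $k$. As $\cA$ is invertible, \eqref{eq:aH} yields
\begin{equation}\label{eq:stable}
I_{H'}=I_H\quad\text{on }\ Y\setminus\pi^{-1}(Z_{H'}).
\end{equation}

We now construct $\beta$. The ideal $g^*I_H$ depends only on the coset $Hg$, so the finite product
$$J=\prod_{Hg\in H\backslash G}g^*I_H$$
is $G$-invariant. Let $\beta\colon Y'\to Y$ be the tower associated with $J$ by (T2). Assertion~(1) holds because $V(I_H)\subset V(I)$.

The ideal $\cL=I_H\cO_{Y'}$ is $H$-invariant. It is invertible, being a factor of the invertible ideal $J\cO_{Y'}$. Since it contains $I\cO_{Y'}$, we can write $I\cO_{Y'}=\cL\cdot I'$ for a unique ideal $I'$. For every subgroup $H'\subset H$, summing the translates of this equality gives
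\begin{equation}\label{eq:residual}
I_{H'}\cO_{Y'}=\cL\cdot(I')_{H'}.
\end{equation}

Let $F\subset V(I')$ be a periodic closed set, and let $H'$ be its stabiliser in $H$, which has finite index. For $h\in H'$ we have $F=h^{-1}(F)\subset V(h^*I')$, hence $F\subset V\big((I')_{H'}\big)$. By \eqref{eq:stable} and \eqref{eq:residual}, $(I')_{H'}$ is the unit ideal outside $(\pi\beta)^{-1}(Z_{H'})$. Therefore $\pi\beta(F)\subset Z_{H'}$, which proves~(2).
\end{proof}

\begin{eg}
Take $X=Y=\mathbb{A}^2_{\C}$ and $I=(x,y^2)$, and let $G$ be generated by $(x,y)\mapsto(x+y,y)$. The translates $(x+my,y^2)$ of $I$ are pairwise distinct, and $I_G=(x,y)$. On the blow-up of the origin, in the chart $x=uy$, we have $I=y\cdot(u,y)$. So $V(I')$ is one point of the exceptional curve. The generator acts on this curve by $u\mapsto u+1$, and the point is not periodic.

If instead $G$ is generated by $(x,y)\mapsto(y,x)$, then again $I_G=(x,y)$, but the same point has period two. This is why one has to pass to a subgroup of finite index.
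\end{eg}

\section{Equivariant K\"ahler models}\label{Sec:Kahler}

We now combine Propositions~\ref{Pro:finite} and~\ref{Pro:periodic}. The argument also controls the locus which is modified.

\begin{pro}\label{Pro:Kahler}
Let $X$ be a compact manifold in the class $\cC$, let $G$ be a subgroup of $\Aut(X)$, and let $U_0$ be a $G$-invariant admissible open set, possibly empty. There is a $G$-tower $\pi\colon Y\to X$ which is an isomorphism over $U_0$ and such that $Y$ is K\"ahler.
\end{pro}

\begin{proof}
Consider the pairs $(\pi,U)$, where $\pi\colon Y\to X$ is a $G$-tower which is an isomorphism over $U_0$, and $U\subset Y$ is an admissible open set containing $\pi^{-1}(U_0)$. One such pair is $(\mathrm{id},U_0)$. Choose a pair for which
$$k=\dim\pi(Y\setminus U)$$
is minimal. If $k=-1$, then $U=Y$ and $Y$ is K\"ahler. Suppose that $k\geq0$.

By Theorem~\ref{Thm:Dem}, there is a K\"ahler current on $Y$ with analytic singularities along an ideal $I$ such that $V(I)\cap U=\emptyset$. The set $Y\setminus V(I)$ is admissible and contains $U$, so $\dim\pi(V(I))=k$ by minimality. Let $\beta\colon Y'\to Y$ and $I'$ be given by Proposition~\ref{Pro:periodic}. The translates of $V(I)$ avoid the invariant set $\pi^{-1}(U_0)$, so $\pi\beta$ is an isomorphism over $U_0$.

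By Lemma~\ref{Lem:pull}, the open set $Y'\setminus V(I')$ is admissible. It contains $\beta^{-1}(U)$, since $I'\supset I\cO_{Y'}$. Let $U'$ be a maximal admissible open set of $Y'$ containing it. The group $G$ permutes the maximal admissible open sets of $Y'$, and there are finitely many of them by Proposition~\ref{Pro:finite}. Hence $Y'\setminus U'$ is a periodic closed subset of $V(I')$. Proposition~\ref{Pro:periodic} gives $\dim\pi\beta(Y'\setminus U')<k$, so the pair $(\pi\beta,U')$ contradicts the minimality of $k$.
\end{proof}

\begin{cor}\label{Cor:singular}
Every compact complex space $X$ in the class $\cC$ has an $\Aut(X)$-equivariant K\"ahler model $Y\to X$. If $X$ is Moishezon, then $Y$ is projective.
\end{cor}

\begin{proof}
All automorphisms of $X$ lift to its canonical resolution of singularities \cite{BM,W2}, which is a manifold in the class $\cC$. Apply Proposition~\ref{Pro:Kahler} to this manifold, with $G=\Aut(X)$ and $U_0=\emptyset$. The last assertion holds because a K\"ahler Moishezon manifold is projective \cite{Mo}.
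\end{proof}

\section{Equivariant quasi-projective models}\label{Sec:Chow}

We turn to the setting (alg), where quasi-projective open sets play the role of admissible ones. Proposition~\ref{Pro:finite} and Theorem~\ref{Thm:Dem} are replaced by the following results of Benoist and of Raynaud--Gruson.

\begin{thm}[\cite{Be}]\label{Thm:Benoist}
A normal variety over an algebraically closed field has only finitely many maximal quasi-projective open subsets.
\end{thm}

The same holds for any space $Y$ as in (alg). Indeed, the largest open subscheme of $Y$ is a dense normal variety which contains every quasi-projective open subset.

\begin{thm}[{\cite[I, Corollaire 5.7.14]{RG}}]\label{Thm:RG}
Let $Y$ be as in \textup{(alg)} and let $U\subset Y$ be a non-empty quasi-projective open subset. There is an ideal $I$ with $V(I)\cap U=\emptyset$ whose blow-up is quasi-projective.
\end{thm}

\begin{lem}\label{Lem:pullalg}
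Let $I$ be an ideal on $Y$ whose blow-up $Y_1$ is quasi-projective, and let $\beta\colon Y'\to Y$ be a $G$-tower. If $I\cO_{Y'}=\cL\cdot I'$ with $\cL$ invertible, then $W=Y'\setminus V(I')$ is quasi-projective.
\end{lem}

\begin{proof}
The ideal $I\cO_W$ is invertible, so $W\to Y$ factors through $Y_1$. The induced map $W\to Y'\times_YY_1$ is an immersion, being a section of the first projection over $W$. The space $Y'\times_YY_1$ is projective over $Y_1$, hence quasi-projective.
\end{proof}

\begin{pro}\label{Pro:Chow}
Let $X$ be as in \textup{(alg)}, let $G$ be a subgroup of $\Aut(X)$, and let $U_0$ be a $G$-invariant quasi-projective open subset, possibly empty. There is a $G$-tower $\pi\colon Y\to X$ which is an isomorphism over $U_0$ and such that $Y$ is quasi-projective.
\end{pro}

\begin{proof}
Consider the pairs $(\pi,U)$, where $\pi\colon Y\to X$ is a $G$-tower which is an isomorphism over $U_0$, and $U\supset\pi^{-1}(U_0)$ is a non-empty quasi-projective open subset of $Y$. Such pairs exist with $\pi=\mathrm{id}$. Choose one for which $k=\dim\pi(Y\setminus U)$ is minimal, and suppose that $k\geq0$.

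Let $I$ be given by Theorem~\ref{Thm:RG}. The set $Y\setminus V(I)$ is quasi-projective and contains $U$, so $\dim\pi(V(I))=k$. Let $\beta\colon Y'\to Y$ and $I'$ be given by Proposition~\ref{Pro:periodic}. As in the proof of Proposition~\ref{Pro:Kahler}, $\pi\beta$ is an isomorphism over $U_0$ and $Y'\setminus V(I')$ contains $\beta^{-1}(U)$.

By Lemma~\ref{Lem:pullalg}, the set $Y'\setminus V(I')$ is contained in a maximal quasi-projective open subset $U'$ of $Y'$. Since $Y'$ is normal, Theorem~\ref{Thm:Benoist} shows that $Y'\setminus U'$ is periodic. It lies in $V(I')$, so $\dim\pi\beta(Y'\setminus U')<k$, a contradiction. Hence $k=-1$ and $Y=U$.
\end{proof}

\begin{cor}\label{Cor:Chow}
Every integral separated algebraic space $X$ of finite type over an algebraically closed field has an $\Aut(X)$-equivariant normal quasi-projective model $Y\to X$. If $X$ is complete, then $Y$ is projective.
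\end{cor}

\begin{proof}
The normalisation of $X$ is finite over $X$, and all automorphisms lift to it. Apply Proposition~\ref{Pro:Chow} to the normalisation. If $X$ is complete, then $Y$ is complete and quasi-projective.
\end{proof}

In particular, the two natural notions of regularisation on a complete model agree.

\begin{cor}
Let $X$ be a variety. A subgroup of $\Bir(X)$ which is birationally conjugate to a group of automorphisms of a complete variety, or of a proper algebraic space, is birationally conjugate to a group of automorphisms of a normal projective variety. \qed
\end{cor}

\section{Applications}\label{Sec:applications}

\subsection{Invariant fibrations and the algebraic reduction}

In the next statement, $X$ need not belong to the class $\cC$.

\begin{pro}\label{Pro:fibration}
Let $\phi\colon X\dashrightarrow B$ be a dominant meromorphic map between compact complex manifolds, with $B$ in the class $\cC$. Let $G$ be a subgroup of $\Aut(X)$ such that each $g\in G$ satisfies $\phi\circ g=g_B\circ\phi$ for some bimeromorphic map $g_B$ of $B$. Then $B$ is bimeromorphic to a compact K\"ahler manifold $V$ on which all the $g_B$ become automorphisms. Moreover, $\phi$ induces a holomorphic map $X'\to V$ on some smooth $G$-equivariant modification $X'$ of $X$.
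\end{pro}

\begin{proof}
We begin with the classical step of viewing the base as a family of subspaces of $X$. Let $\Gamma\subset X\times B$ be the graph of $\phi$, and let $\Gamma_b\subset X$ be its fibre over $b$. By Hironaka's flattening theorem \cite{Hi}, there is a modification $B_1\to B$ over which the strict transform of $\Gamma$ is flat. This gives a holomorphic map $\gamma$ from $B_1$ to the Douady space of $X$ \cite{Do}, which sends a general point $b$ to $\Gamma_b$. Its image $W$, with the reduced structure, is an irreducible compact complex space.

For general $b$, the subspace $\Gamma_b$ meets the domain of definition of $\phi$, and $\phi$ takes the value $b$ on the intersection. So $\gamma$ is injective on a dense Zariski open set, and $W$ is bimeromorphic to $B$.

Let $g\in G$. Over the dense Zariski open set of $B$ on which $g_B$ is an isomorphism onto its image, the map $(g,g_B)$ sends $\Gamma$ isomorphically to $\Gamma$. Hence $g(\Gamma_b)=\Gamma_{g_B(b)}$ for general $b$. The automorphism of the Douady space induced by $g$ therefore preserves $W$, and its restriction to $W$ corresponds to $g_B$.

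Let $V\to W$ be an $\Aut(W)$-equivariant K\"ahler model (Corollary~\ref{Cor:singular}). The graph of $X\dashrightarrow V$ is a $G$-invariant subspace of $X\times V$, and we take for $X'$ its canonical resolution.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThmD}]
Let $\phi\colon X\dashrightarrow B$ be an algebraic reduction, so that $B$ is a projective manifold and $\phi^*\C(B)$ is the field of meromorphic functions of $X$. The group $\Aut(X)$ acts on this field, so Proposition~\ref{Pro:fibration} applies. The manifold $V$ is K\"ahler and Moishezon, hence projective.
\end{proof}

\subsection{Endomorphisms of non-K\"ahler manifolds}

Let $X$ be a compact manifold of dimension $n$ in the class $\cC$. Denote by $N(X)$ the union of the complements of its maximal admissible open sets. By Proposition~\ref{Pro:finite} this is an analytic subset, and it is empty if and only if $X$ is K\"ahler. Theorem~\ref{ThmE} thus follows from the next proposition.

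\begin{pro}\label{Pro:endo}
Every irreducible component of $N(X)$ has dimension between $1$ and $n-2$. If $f\colon X\to X$ is a finite holomorphic map, then $f^{-1}(N(X))=N(X)$.
\end{pro}

\begin{proof}
Let $U$ be a maximal admissible open set. By Theorem~\ref{Thm:Dem} and maximality, $U=X\setminus V(I)$ for a K\"ahler current $T$ with analytic singularities along some ideal $I$. Write $I=\cL\cdot I'$, where $\cL$ is invertible and $V(I')$ has codimension at least two. Lemma~\ref{Lem:pull}, with $\beta=\mathrm{id}$, and maximality give $V(I)=V(I')$.

Suppose that $V(I)$ has an isolated point $x$. Let $u$ be a potential of $T$ near a small closed coordinate ball centred at $x$. For $A$ large, the function $\max(u,|z|^2-A)$ is equal to $u$ near the boundary sphere, is strictly plurisubharmonic, and is bounded near $x$. Using it in place of $u$ shows that $U\cup\{x\}$ is admissible, a contradiction. This proves the first assertion.

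Now let $f$ be finite; it is then surjective and open. We check two facts about an admissible open set $U$, for which we fix a K\"ahler current $T\geq\omega$ that is smooth on~$U$.

First, $f^{-1}(U)$ is admissible. Take a partition of unity $(\rho_j)$ subordinate to a finite cover of $X$ by balls $B_j$. Each $f^{-1}(B_j)$ is Stein, so it carries a smooth strictly plurisubharmonic function $\chi_j$. Put $\chi=\sum_j(\rho_j\circ f)\chi_j$. On the kernel of $df$, the form $dd^c\chi$ is equal to $\sum_j(\rho_j\circ f)\,dd^c\chi_j$, hence is positive definite. By compactness, $f^*\omega+\delta\,dd^c\chi>0$ for small $\delta>0$. So $f^*T+\delta\,dd^c\chi$ is a K\"ahler current, smooth on $f^{-1}(U)$.

Secondly, $f(U)$ is contained in an admissible open set. On $H^{1,1}_{\mathrm{BC}}(X,\mathbb{R})$ the map $f_*f^*$ is multiplication by $\deg f$, so $f^*$ is bijective. We can thus write $T=f^*\theta+dd^c\varphi$ with $\theta$ smooth and closed. Let $\psi$ be as in Lemma~\ref{Lem:max}. Since $f$ is open and $\varphi$ is smooth on $U$, the function $\psi$ is locally bounded on $f(U)$. It remains to apply Theorem~\ref{Thm:Dem} to the K\"ahler current $\theta+dd^c\psi$.

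If $U$ is maximal, choose a maximal admissible open set $U_1$ containing $f(U)$. Then $f^{-1}(U_1)$ is admissible and contains $U$, so $U=f^{-1}(U_1)$. The map $U\mapsto U_1$ is therefore injective, and it is a permutation of the finite set of maximal admissible open sets. Hence $f^{-1}$ permutes these sets, and preserves $N(X)$.
\end{proof}

\begin{rem}
The open set $X\setminus N(X)$ is admissible and $\Aut(X)$-invariant. By Proposition~\ref{Pro:Kahler}, the model of Theorem~\ref{ThmB} can be chosen to be an isomorphism over it.
\end{rem}

\subsection{Automorphism groups in the class \texorpdfstring{$\cC$}{C}}

Let $X$ be a compact complex space in the class $\cC$, and let $\pi\colon Y\to X$ be given by Corollary~\ref{Cor:singular}. The map $g\mapsto\pi^{-1}g\pi$ embeds $\Aut(X)$ into the automorphism group of a compact K\"ahler manifold of the same dimension.

\begin{proof}[Proof of Theorem~\ref{ThmF}]
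For subgroups of $\Aut(Y)$, the three assertions are respectively \cite[Theorem~1.5]{CWZ}, the main theorem of \cite{DS}, and the main theorem of \cite{Ca}. Assertions (1) and (3) depend only on the abstract group $G$ and on $n$. For (2), note that $g$ is a topological factor of $\pi^{-1}g\pi$, so the latter has positive entropy whenever $g$ does.
\end{proof}

\end{document}
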